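# Finite-time collision of smooth SQG patches in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the patch problem for the surface quasi-geostrophic equation is not globally well posed. We construct two bounded patches in $\mathbb R^2$ with $C^\infty$ boundaries, initially a positive distance apart, which pinch off and collide in finite time while their curvature blows up. There is no boundary and no external force.

## 1. Introduction

The surface quasi-geostrophic (SQG) equation is, after a constant rescaling of time,
$$\partial_t\theta+\mathbf u\cdot\nabla\theta=0,\qquad \mathbf u=\nabla^\perp(G*\theta),\qquad G(x,y)=\frac1{2\sqrt{x^2+y^2}},$$
where $(v_1,v_2)^\perp=(-v_2,v_1)$. A *smooth patch solution* is a function $\theta=\sum_i\theta_i1_{\Omega_i(t)}$, where the $\Omega_i(t)$ are bounded domains whose boundaries are disjoint, smooth, simple closed curves. Their clockwise parametrizations $z_i(\sigma,t)$ satisfy
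$$\partial_tz_i\cdot\partial_\sigma z_i^\perp=\sum_l\theta_l\oint G\big(z_i(\sigma)-z_l(\sigma')\big)\,\partial_\sigma z_l(\sigma')\cdot\partial_\sigma z_i(\sigma)^\perp\,d\sigma'.\tag{1.1}$$

Local existence and uniqueness go back to Rodrigo [R], Gancedo [G] and Córdoba–Córdoba–Gancedo [CCG]. Chen and Sun [CS] recently reached $H^2$ boundaries. Simulations suggest that singularities form [CFMR, SD], but whether they do has remained open; see [CS, GSP].

### Previous results

Singularities are known for other members of the family $\mathbf u=\nabla^\perp(-\Delta)^{-1+\alpha}\theta$, in which SQG is $\alpha=\frac12$.

- On the half-plane, patches touching the wall can become singular for $0<\alpha<\frac1{24}$ (Kiselev–Ryzhik–Yao–Zlatoš [KRYZ]) and $0<\alpha<\frac16$ (Gancedo–Patel [GP]). Zlatoš [Z] treats non-patch solutions there for $0<\alpha\le\frac14$.
- On the plane, Jeon and Zlatoš [JZ2] obtain singularities for $0<\alpha\le\frac16$ with patches that are allowed to touch.
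- For $\frac78<\alpha<1$, Gómez-Serrano and Pasquariello [GSP] construct an unbounded self-similar front that forms a corner.
- For $\frac12<\alpha<1$, blow-up of classical solutions with an external force is proved in [CDLM].

None of these results covers SQG, and none covers bounded, separated patches in the plane for any $\alpha$.

In the other direction, two arcs of an SQG patch boundary cannot collide in isolation while the curvature stays bounded (Gancedo–Strain [GS]), or even while its maximum is integrable in time (Kiselev–Luo [KL]). Jeon and Zlatoš [JZ1] observed that these arguments fail when more than two arcs approach one point. They excluded such collisions under uniform regularity bounds when $\alpha\le\frac14$.

### The result

**Theorem.** *For every $p>1$ sufficiently close to $1$ there are $T>0$ and a smooth patch solution of SQG on $\mathbb R^2$,*
$$\theta=1_{\Omega(t)}-1_{\Omega^*(t)},\qquad -T\le t<0,$$
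*with the following properties. The domain $\Omega(t)$ is bounded and simply connected, has $C^\infty$ boundary, and has closure in $\{y>0\}$. The domain $\Omega^*(t)$ is its mirror image in $\{y=0\}$. As $t\uparrow0$,*
$$\operatorname{dist}(\Omega(t),\Omega^*(t))\approx|t|^p,\qquad \max_{\partial\Omega(t)}|\mathrm{curvature}|\approx|t|^{p-2}.$$

*More precisely, there are a Lipschitz function $x_*(t)$ and functions $Y_1>Y_2>0$ of $(x,t)$, analytic and homogeneous of degree $p$ on $\{t\le0\}\setminus\{0\}$, as follows. In the strip $|x|\le1$, the translate $\Omega(t)-(x_*(t),0)$ is $\{y_2<y<y_1\}$, and*
$$|\partial_x^i(y_j-Y_j)|\le C_i\,(x^2+t^2)^{(p+\delta-i)/2}\quad(i\ge0),\qquad\delta=\tfrac32(p-1).\tag{1.2}$$
*Outside this strip the boundaries stay uniformly smooth and separated.*

Thus each patch pinches off, and four arcs meet at one point at $t=0$. The $H^2$ norm of the boundary blows up. The maximal curvature is integrable in time, so the criterion of [KL] does not extend to collisions of four arcs. We make no claim about stability, about a single patch in the plane, or about smooth $\theta$.

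### Method

We start from the two-front contour dynamics of Hunter, Shu and Zhang [HSZ]. We use their description of interacting fronts as coupled graphs, their reflection in a flat wall, and their Bessel-function dispersion relation.

For a filament and its mirror image, the long-wave limit of this system is elliptic in $(x,t)$. We show that it has a collapsing self-similar solution. The filament instability of [HSZ] prevents us from correcting this solution by solving a Cauchy problem, since it suggests amplification of order $\exp(c|t|^{1-p})$.

We therefore treat the linearized equation as an equation of mixed type and prescribe no initial or final data. The key fact is that every neutral wave has nonzero group velocity (Lemma 2), so no wave is trapped near the collision.

This use of multipliers and duality follows Morawetz [M] and Duistermaat–Hörmander [DH]. A time-dependent Sobolev exponent absorbs logarithmic losses, as in [BC]. The nonlinear step replaces Nash–Moser iteration by Bony–Meyer paralinearization and a fixed point theorem, as in [H2].

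Throughout,
$$\tau=-t,\qquad\nu=p-1\in(0,\tfrac1{10}],\qquad\delta=\tfrac32\nu,\qquad\gamma=\tfrac14\nu .$$

## 2. Two fronts and their images

Consider graphs $y_1>y_2>0$ and their images $y_3=-y_1$, $y_4=-y_2$. Give them the signs $e_1=e_3=1$ and $e_2=e_4=-1$. Their contribution to (1.1) is
$$\partial_ty_j=\sum_le_l\int\big(y_l'(x')-y_j'(x)\big)\,G\big(x-x',y_j(x)-y_l(x')\big)\,dx'.\tag{2.1}$$
We will often use the identities $\sum e_l=0$ and $\sum e_ly_l=0$.

### 2.1. The profile

The long-wave limit of (2.1), justified in Section 4, is
$$\partial_ty_j=\sum_{l\ne j}e_l\log|y_j-y_l|\;\partial_x(y_j-y_l).\tag{2.2}$$
Put $D=y_1+y_2$, $H=y_1-y_2$ and $r=H/D$. Then (2.2) reads
$$D_t=c_0D_x+B_0H_x,\qquad H_t=c_0H_x+A_0D_x,\tag{2.3}$$
where
$$c_0=\log\frac{1+r}{1-r},\qquad A_0=\log(1-r^2),\qquad B_0=\log\frac{1-r^2}{r^2}.$$
For $r^2<\frac12$ we have $A_0B_0<0$, so the system is elliptic.

**Lemma 1.** *For $p>1$ close to $1$, system (2.2) has a solution $Y_1>Y_2>0$ that is homogeneous of degree $p$ and analytic on a conic neighborhood of $\{t\le0\}\setminus\{0\}$. Its ratio $r$ takes values in a compact subset of $(0,\frac14)$.*

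*Proof.* Let $W=r^2B_0-A_0>0$, so that $W'=2rB_0$. Consider
$$(pWF')'+\Big(c_0'+\frac{|A_0|B_0}{pW}\Big)F=0.\tag{2.4}$$
We first find a solution with two zeros in $(0,\frac14)$.

Put $b=1-2\log r$. Since $r^2\le|A_0|\le r^2/(1-r^2)$ and $B_0=b-1-|A_0|$, we have
$$W\le r^2b,\qquad c_0'+\frac{|A_0|B_0}{W}\ge2+2|A_0|+\frac{B_0}b>3-\frac1b .$$
The function $F_0=b^{1/2}(b-4)$ solves $(r^2bF_0')'+(3-1/b)F_0=0$ and vanishes at $r_1=e^{-3/2}<\frac14$. Integration by parts therefore gives, for $p=1$,
$$\int_0^{r_1}\Big[pWF_0'^2-\Big(c_0'+\frac{|A_0|B_0}{pW}\Big)F_0^2\Big]dr<0.$$
Cutting $F_0$ off on $[r_0,2r_0]$ changes this integral by $O(r_0|\log r_0|^4)$. So the form takes a negative value on $H^1_0(r_0,r_1)$ for some $r_0>0$, and this persists for $p$ near $1$. By Sturm's theorem, (2.4) has a solution $F$ that is positive between two consecutive zeros $r_+<r_-$ in $[r_0,r_1]$.

Set $f=W^{1/(2p)}F$ and $g=W^{1/(2p)}(c_0F+pWF')$. By (2.4),
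$$fg'-gf'=-W^{1/p}\,\frac{(pWF')^2+|A_0|B_0F^2}{pW}<0 .$$
Hence the polar angle of $(g,f)$ increases from $0$ to $\pi$ on $[r_+,r_-]$, with nonzero derivative. The formula
$$(x,\tau)=D^{1/p}\big(g(r),f(r)\big)$$
therefore defines analytic functions $D$ and $r$, homogeneous of degrees $p$ and $0$, on a conic neighborhood of the punctured closed half-plane. Put $H=rD$.

To check (2.3), restrict to $\tau=1$, where $x=c_0+pWF'/F$ and $D=f^{-p}$. With $Q=(x-c_0)^2-A_0B_0$ we obtain
$$r_x=-\frac{pW}Q,\qquad\frac{D_x}D=\frac{p(x-c_0+rB_0)}Q,\qquad\frac{H_x}H=\frac{p(x-c_0+A_0/r)}Q.$$
Thus $(x-c_0)D_x-B_0H_x=pD$ and $(x-c_0)H_x-A_0D_x=pH$. By homogeneity this is (2.3). ∎

### 2.2. The dispersion relation

Linearizing (2.1) at flat fronts, as in [HSZ, §4], gives $w_t=ikMw$ for $w=(w_1,w_2)$, where
$$(Mw)_j=-e_j\Big(\log\frac{|k|}2+\gamma_E\Big)w_j+\sum_{l\ne j}e_l\Big[K_0(|k||y_j-y_l|)\,w_l+\log|y_j-y_l|\,w_j\Big].\tag{2.5}$$
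Here $w_3=-w_1$, $w_4=-w_2$, $K_0$ is the modified Bessel function, and $\gamma_E$ is Euler's constant.

Put
$$\kappa=|k|D,\qquad E(z)=K_0(z)+\log(z/2)+\gamma_E,\qquad E_\pm=E(\kappa(1\pm r)).$$
We call $(v_1,v_2)$ the *front coordinates* on $\mathbb C^2$, and $(v_1-v_2,v_1+v_2)/\sqrt2$ the *rotated coordinates*. In rotated coordinates the transpose of $M$ is
$$M^T=\begin{pmatrix}c&B\\A&c\end{pmatrix},\qquad
\begin{aligned}c&=c_0-\tfrac12(E_+-E_-),\\A&=A_0-\tfrac12(E_++E_-)-E(\kappa r)+E(\kappa),\\B&=B_0-\tfrac12(E_++E_-)+E(\kappa r)-E(\kappa).\end{aligned}\tag{2.6}$$
A prime on $A$, $B$ or $c$ denotes $\kappa\partial_\kappa$. Let $q=B/A$.

**Lemma 2.** *Let $0<r\le\frac14$ and $\kappa>0$. Then $A\le\frac12A_0<0$, $A<B$ and $B'<0$. If $s$ is real and $s^2=q$, then $|s|<1$ and*
$$V:=-2B-B'-qA'-2s(c+c')\ \ge\ 2|B|+0.18 .$$

*Proof.* The function $\mathsf e(z)=zE'(z)=1-zK_1(z)$ increases from $0$ to $1$, because $(zK_1)'=-zK_0$. Since $E(0)=0$, we have $E\ge0$.

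Convexity of $K_0$ gives $\frac12(E_++E_-)-E(\kappa)\ge\frac12A_0$, so $A\le\frac12A_0$. Also
$$B-A=2\big(K_0(\kappa r)-K_0(\kappa)\big)>0.\tag{2.7}$$
With $\mathsf e_\pm=\mathsf e(\kappa(1\pm r))$,
$$-B'=\tfrac12(\mathsf e_++\mathsf e_-)+\mathsf e(\kappa)-\mathsf e(\kappa r)>0,\qquad-A'=\tfrac12(\mathsf e_++\mathsf e_-)-\mathsf e(\kappa)+\mathsf e(\kappa r).$$

We use the tabulated bounds $K_0(3)<0.04$ and $3K_1(3)<0.13$. At $\kappa=1/r$ we have $\kappa(1-r)\ge3$, and so
$$B>\tfrac12(A+B)\ge\tfrac12\log\tfrac{15}{16}+\log2-\gamma_E-K_0(3)>0.$$
Hence $q\ge0$, which means $B\le0$, forces $\kappa(1-r)\ge3$. In that case $0\le q<1$ and
$$-B'\ge0.87,\qquad -A'\ge-0.13,\qquad -0.065\le c'\le0 .$$
Moreover
$$0\le c=\operatorname{artanh}r+\tfrac12\big[K_0(\kappa(1-r))-K_0(\kappa(1+r))\big]\le0.28.$$
Therefore $V\ge2|B|+0.87-0.13-0.56$. ∎

From now on $M,A,B,c,q,\kappa$ are evaluated at $y_j=Y_j(x,t)$. As $\kappa\to\infty$, both $|A|$ and $|B|$ grow like $\log\kappa$. By (2.7), $q-1$ and the off-diagonal entries of $M$ in front coordinates decay exponentially in $\kappa$.

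## 3. The reference curve and the symbol calculus

For $-1\le t<0$, keep the graphs $y=Y_1,Y_2$ on $|x|\le3$. Interpolate them to the constants $2$ and $1$ on $3\le|x|\le4$, and close them with two fixed smooth caps in $\{|x|\ge4,\ y>0\}$. This gives a clockwise simple curve $z^0(\sigma,t)$, with $\sigma$ in a fixed circle $\mathbb T$ and $x=\pm\sigma+\text{const}$ on the two graphs.

Fix a smooth, time-independent, outward transversal field $\mathbf n(\sigma)$, equal to $(0,\pm1)$ on the graphs. Over $|x|<3$ we identify a displacement $w\mathbf n$ with the pair $(w_1,w_2)$ of vertical displacements, and we use $x$ as the coordinate on both graphs.

Let $\mathsf d(\sigma)=|x|$ for $|x|\le3$, extended smoothly with values in $[3,4]$. Put
$$\rho=(\mathsf d^2+t^2)^{1/2},\qquad\xi=\rho k,\qquad\ell=\log(e+\xi^2),\qquad|u|_i=\sum_{i'\le i}\sup|(\rho\partial_\sigma)^{i'}u|.$$
Then $\rho\ge\tau$ and $\kappa\approx\rho^\nu|\xi|$. We write $\rho'=\rho(\sigma',t)$ and $\langle\xi\rangle=(1+\xi^2)^{1/2}$. Fix an even cutoff $\chi$ that equals $1$ near $0$ and has sufficiently small support.

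A *weight* is a positive function $P$ satisfying, uniformly in $t$,
$$\frac{P(\sigma,t,\xi)}{P(\sigma',t,\xi')}\le C\Big(\frac\rho{\rho'}+\frac{\rho'}\rho\Big)^C\Big(\frac{\langle\xi\rangle}{\langle\xi'\rangle}+\frac{\langle\xi'\rangle}{\langle\xi\rangle}\Big)^C.$$
A symbol $a(\sigma,t,k)$ belongs to $S(P)$ if
$$|(\rho\partial_\sigma)^i(\rho^{-1}\partial_k)^ja|\le C_{ij}P\langle\xi\rangle^{i/10-j}.$$
It belongs to $S_{\rm reg}(P)$ if these bounds hold without the factor $\langle\xi\rangle^{i/10}$, also after any number of derivatives $\rho\partial_t$. Over $|x|<3$ symbols are $2\times2$ matrices, with off-diagonal entries supported in $|x|\le2$.

Let $\operatorname{Op}(a)$ be the Weyl quantization with its kernel multiplied by $\chi((\sigma-\sigma')/\rho(\frac{\sigma+\sigma'}2,t))$. Put $S_j=\operatorname{Op}(\chi(2^{-j}\xi))$ for $j\ge0$, $S_{-1}=0$, and $\Delta_j=S_j-S_{j-1}$. For a small $T_0>0$, fixed in Section 6, define
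$$[v]_P^2=\sum_{j\ge0}\int P|_{\xi=2^j}\,|\Delta_jv|^2\,d\sigma,\qquad\|v\|_P^2=\int_{-T_0}^0[v]^2_P\,dt .$$

In a *chart* $\sigma=\sigma_0+\rho_0X$, with $\rho_0=\rho(\sigma_0,t)$, these are ordinary symbols of type $(1,\frac1{10})$ and ordinary Littlewood–Paley norms, with uniform bounds. All the kernels are supported where $\rho\approx\rho'$. A partition of unity therefore gives the following facts from the standard calculus [H1, Theorems 18.5.4, 18.6.3, 18.6.14].

**(C1)** If $a\in S(P)$ and $P^2\le P'P''$, then $|\langle\operatorname{Op}(a)v,g\rangle|\lesssim[v]_{P'}[g]_{P''}$. The norms with weights $P$ and $1/P$ are dual, up to constants.

**(C2)** If $a\in S(P)$ and $b\in S(P')$, then $\operatorname{Op}(a)\operatorname{Op}(b)$ has symbol $ab+\frac1{2i}\{a,b\}$ modulo $S(PP'\langle\xi\rangle^{-9/5})$. Here $\{a,b\}=a_kb_\sigma-a_\sigma b_k$.

**(C3)** (Sharp Gårding inequality for systems.) Let $P\in S(P)$ and $P'\in S(P')$, with $P'\lesssim\langle\xi\rangle^{1/5}P$. If $a\in S(\langle\xi\rangle^{1/5}P)$ is Hermitian and $a\ge P-P'$, then
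$$C^{-1}[v]_P^2\le\langle\operatorname{Op}(a)v,v\rangle+C[v]^2_{P'+\langle\xi\rangle^{-1/2}P}.$$

The kernel cutoffs and their time derivatives produce operators that are uniformly smoothing in the charts and are supported where $\rho\approx\rho'$. They satisfy every remainder bound below, and we do not display them.

## 4. The equation for the correction

We look for the boundary of $\Omega(t)$, in a frame moving with horizontal velocity $U(t)$, in the form
$$z=z^0+w\mathbf n,\qquad w=\rho^{p+\delta}u.$$
Write $z^*$ for the mirror image of $z$. Equation (1.1) becomes
$$(\mathbf n\cdot z_\sigma^\perp)\,w_t=\oint\big[G(z-z')z'_\sigma+G(z-z^{*\prime})z^{*\prime}_\sigma\big]\cdot z_\sigma^\perp\,d\sigma'-\big((U,0)+z^0_t\big)\cdot z_\sigma^\perp,\tag{4.1}$$
where a prime means evaluation at $\sigma'$.

Call $u$ *admissible* if it is continuous in $t$ with values in $C^5$ and $|u(t)|_5\le c_*$ for all $t$. The operators $S_j$ are uniformly bounded in $|\cdot|_5$. We fix $c_*$ so small that $u$, and every convex combination of the $S_ju$, defines a simple curve in $\{y>0\}$ on which $y_2\approx y_1-y_2\approx\rho^p$.

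### 4.1. The far field

The *near part* of the integral in (4.1) consists of two pieces:

- the self-interaction, cut off by $\chi((\sigma'-\sigma)/\rho)$;
- the interactions with the other three graphs, cut off by $\chi_0(x)\chi((x'-x)/\rho)$.

Here $\chi_0=1$ on $[-1,1]$ and $\operatorname{supp}\chi_0\subset[-2,2]$. The rest of the integral has the form $\mathcal U(\sigma,z(\sigma))\cdot z_\sigma^\perp$, where $\mathcal U$ is smooth in both arguments.

For $|x|\le1$, $\mathcal U$ is the same function $\mathcal U(x,y)$ on both graphs. Up to a smooth bounded term it equals
$$\sum_le_l\int_{|x'|<3}\Big(1-\chi\Big(\frac{x'-x}\rho\Big)\Big)G\big(x-x',y-y_l(x')\big)\,\big(1,y_l'(x')\big)\,dx'.$$
On the support of the integrand, $|x-x'|\approx\rho+\rho'$. Expand $G$ in $y_l$ and use $\sum e_l=\sum e_ly_l=\sum e_ly_l'=0$. This bounds the summed integrand by $C|x-x'|^{2\nu-1}$. The same argument for derivatives gives
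$$|\mathcal U|\lesssim1,\qquad|\nabla^i\mathcal U|\lesssim\rho^{2\nu-i}\quad(i\ge1).$$

We choose $U(t)=\mathcal U_1(0,0)$. By symmetry $\mathcal U_2(x,0)=0$. Hence, for $|y|\lesssim\rho^p$,
$$|U|\lesssim1,\qquad|\mathcal U_1-U|\lesssim\rho^{2\nu},\qquad|\mathcal U_2|\lesssim\rho^{3\nu}.\tag{4.2}$$
The last two bounds persist under the derivatives $\rho\partial_x$ and $\rho^p\partial_y$.

Freeze $\mathcal U$ and $U$ at the values determined by $u$. Solve (4.1) for $w_t$, evaluate all remaining occurrences of the curve at $u_*$, and multiply by $\rho^{1-p-\delta}$. Call the result $N_u(u_*)$. Then (4.1) is
$$\big(\rho\partial_t+(p+\delta)\rho_t\big)u=N_u(u).\tag{4.3}$$

### 4.2. The equation in a chart

In a chart with $|x|\le1$, put $\varepsilon=\rho_0^\nu$ and $y_j=\rho_0^p\eta_j(X)$. Then $\eta$ differs from the rescaled profile $\eta^0$ by $\rho_0^\delta u$ times a smooth bounded factor.

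Write $\delta_hf=(f(X+h)-f(X))/h$, and abbreviate $\chi(h\rho_0/\rho)$ to $\chi$. A *one-curve term* is an expression of the form
$$\Phi(X,\eta_j,\eta_j')\qquad\text{or}\qquad\int\chi\operatorname{sgn}(h)\,\Phi(X,h,\eta_j,\eta_j',\delta_h\eta_j,\delta_h\eta_j')\,dh,$$
with $\Phi$ real and uniformly smooth. By (2.1) and (4.2), the equation in the chart is
$$\rho_0\partial_t\eta_j=e_jJ\eta_j+\sum_{l\ne j}e_lI_{jl}(\eta)+\varepsilon^2(\text{one-curve terms}),\tag{4.4}$$
where
$$Jf=\int\chi\,\frac{f'(X+h)-f'(X)}{2|h|}\,dh,\qquad I_{jl}=\int\chi\,\big(\eta_l'(X+h)-\eta_j'(X)\big)\,G(h,\varepsilon b_h)\,dh,$$
and $b_h=\eta_j(X)-\eta_l(X+h)$. Since $\chi$ has small support, $|b_h|\approx1$. For $|b|\approx1$ and $i\ge1$,
$$|\partial_b^i\partial_h^jG(h,\varepsilon b)|\lesssim\varepsilon^2(|h|+\varepsilon)^{-3-j}.\tag{4.5}$$

In the remaining charts $\rho\approx\varepsilon\approx1$. There the right side is $\chi_0$ times the first two terms of (4.4), plus one-curve terms in $w$. Indeed, the self-interaction of a general curve is
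$$\int\chi\operatorname{sgn}(h)\,\frac{\delta_hz_\sigma\cdot z_\sigma^\perp}{2|\delta_hz|}\,dh .$$

For uniformly smooth $\eta$ we claim that
$$e_jJ\eta_j+\sum_{l\ne j}e_lI_{jl}=\sum_{l\ne j}e_l\log|\eta_j-\eta_l|\,(\eta_j-\eta_l)'+O\big(\varepsilon^2\langle\log\varepsilon\rangle\big).\tag{4.6}$$
The same bound holds after differentiation in $X$ or in any smooth parameter.

To see this, use (4.5) to write
$$G(h,\varepsilon b_h)=G(h,\varepsilon b_0)-h\eta_l'(X)\,\partial_bG(h,\varepsilon b)|_{b=b_0}+O\Big(\frac{\varepsilon^2}{|h|+\varepsilon}\Big).\tag{4.7}$$
The middle term is odd in $h$, so it contributes $O(\varepsilon^2\langle\log\varepsilon\rangle)$ to $I_{jl}$. The even part of $\eta_l'(X+h)-\eta_l'(X)$ is $O(h^2)$, and
$$h^2\Big|G(h,\varepsilon b_0)-\frac1{2|h|}\Big|\lesssim\frac{\varepsilon^2}{|h|+\varepsilon}.$$
Finally,
$$\int\chi\,G(h,y)\,dh=C_\chi(X)-\log|y|+O(y^2).\tag{4.8}$$
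Together these give
$$I_{jl}=J\eta_l+(\eta_l'-\eta_j')\big(C_\chi-\log|\varepsilon b_0|\big)+O(\varepsilon^2\langle\log\varepsilon\rangle).$$
In the sum over $l$, the terms containing $J$, $C_\chi$ and $\log\varepsilon$ cancel. This proves (4.6).

**Lemma 3.** *Let $u$ be admissible.*

*(a) For all $i$, $|(\rho\partial_\sigma)^iN_u(0)|\lesssim\rho^\gamma$.*

*(b) Let $u_*$ be a convex combination of $S_{-1}u,\dots,S_ju$. Suppose that $|(\rho\partial_\sigma)^iv_m|\lesssim2^{ij}H_m$ on $\{\rho'\approx\rho(\sigma)\}$, for all $i$ and $m=1,2$. Then*
$$|(\rho\partial_\sigma)^iN_u''(u_*)[v_1,v_2](\sigma)|\lesssim\rho^\gamma\,2^{(i+4)j}H_1H_2 .$$

*Proof.* (a) By Lemma 1, (4.4) and (4.6), $N_u(0)$ and its derivatives are $O(\rho^{2\nu-\delta}\langle\log\rho\rangle)$.

(b) The term $J$ is linear. In the second variation of $I_{jl}$, at least one $b$-derivative falls on $G$. By (4.5) the resulting kernels are bounded in $L^1(dh)$. The one-curve terms are integrals of smooth functions of quantities controlled by two derivatives of $\eta$.

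Now apply the chain and Leibniz rules at fixed $h$, using $|u_*|_{i+2}\lesssim2^{ij}$. The normalizations contribute the factor $\rho^{2\delta}\rho^{-\delta}\lesssim\rho^\gamma$. ∎

### 4.3. The paralinearized operator

Define
$$\mathcal T_u=\sum_{j\ge0}N_u'(S_{\lfloor j/10\rfloor}u)\,\Delta_j,\qquad\mathcal A_u=\rho^{p+\delta-1}\,\mathcal T_u\,\rho^{-p-\delta}.$$

**Lemma 4.** *Uniformly for admissible $u$, the operator $\mathcal A_u$ has a symbol $\mathfrak a$ of the form*
$$\rho\,\mathfrak a=i\xi\Big(\chi_0(x)(1-\chi(\xi))M+\rho^{\nu+\gamma}m\Big)+R_0+\rho^\gamma R.\tag{4.9}$$
*Here $m$ is real and diagonal in front coordinates, $m,\ \rho\partial_\sigma m,\ R\in S(\ell)$, and $R_0\in S_{\rm reg}(1)$ is independent of $u$.*

*Moreover, let $\mathcal A_\infty$ be the linearization of the right side of (2.2) at $Y$. Rescale $(x,t)$ by a factor $\lambda\to0$. On each test function supported away from the origin, $\lambda\mathcal A_u$ then converges to $\mathcal A_\infty$, with all $x$-derivatives, uniformly in $t<0$ and $u$.*

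*Proof.* We compute left symbols in a chart, writing $\xi$ also for the variable dual to $X$.

*A kernel estimate.* Suppose that $g(X,h)$ is supported in $|h|\le1$ and satisfies
$$|\partial_X^i\partial_h^jg|\lesssim\frac{\varepsilon}{(|h|+\varepsilon)^2}\,\langle\xi\rangle^{i/10}\Big(\frac1{|h|+\varepsilon}+\langle\xi\rangle^{1/10}\Big)^j.\tag{4.10}$$
Then $\hat g=\int ge^{i\xi h}dh$ obeys the bounds of $S(\langle\varepsilon\xi\rangle^{-1})$ at that frequency. Indeed, by integration by parts, the dyadic piece $|h|+\varepsilon\approx d$ contributes to $\partial_X^i\partial_\xi^j\hat g$ at most
$$C_n\,\langle\xi\rangle^{i/10}\,(\varepsilon/d)\,d^j\,\big(1+\min(d\langle\xi\rangle,\langle\xi\rangle^{9/10})\big)^{-n}$$
for every $n$, and we sum over $d\gtrsim\varepsilon$. If $g$ is smooth in $t$ and the powers of $\langle\xi\rangle$ are absent from (4.10), we obtain regular symbol bounds.

*The unperturbed part.* Let $\mathcal A^0$ be $\chi_0$ times the linearization at $\eta^0$ of the first two terms of (4.4), divided by $\rho_0$. It is independent of $u$. For bounded $\xi$, the symbol of $\rho_0\mathcal A^0$ is bounded with all derivatives. This follows by differentiating (4.6) in the directions $\cos\xi X$ and $\sin\xi X$.

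For $\xi$ away from $0$, the linearization of $I_{jl}$ has symbol
$$i\xi\int\chi\,G(h,\varepsilon b_h)\,(e^{i\xi h}w_l-w_j)\,dh,$$
plus terms containing $\partial_bG$. By (4.5) and the kernel estimate, the latter lie in $S_{\rm reg}(1)$.

Let $g_0=\chi\,(G(h,\varepsilon b_h)-G(h,\varepsilon b_0))$. Then $g_0/\varepsilon$ satisfies (4.10), so $\xi\hat g_0\in S_{\rm reg}(1)$. The integral $\int g_0\,dh$ is real, and it is $O(\varepsilon^2\langle\log\varepsilon\rangle)$ by (4.7). We put it, together with the error in (4.8), into $\rho^{\nu+\gamma}m$.

Up to rapidly decreasing regular symbols,
$$\int\chi\,G(h,y)e^{i\xi h}dh=K_0(|\xi y|),\qquad\int\chi\,\frac{e^{i\xi h}-1}{2|h|}\,dh=-\log\frac{|\xi|}2-\gamma_E-C_\chi .$$
Summing over $l$ and using (4.8) gives exactly (2.5). Thus $\mathcal A^0$ has the form (4.9).

*The rest.* Since $\sum\Delta_j=1$, it remains to treat the other terms of $N_u'(u_*)\Delta_j$, where $u_*=S_{\lfloor j/10\rfloor}u$. The function $u_*$ has five bounded derivatives, and each further derivative costs $2^{j/10}$. Let $\langle\xi\rangle\gtrsim2^j$.

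The kernels in $I_{jl}'(\eta)-I_{jl}'(\eta^0)$ are $\rho^\delta$ times kernels satisfying (4.10). The coefficient of $w_j'(X)$ is real and contributes $i\xi\rho^\delta m$. All other terms lie in $S(\rho^\delta/\varepsilon)$.

The linearization of a one-curve term consists of a real first-order differential operator and of real operators
$$f\mapsto\int g(X,h)\,\frac{f(X+h)-f(X)}{|h|}\,dh$$
applied to $w_j$ and $w_j'$. Write $g=g(X,0)\chi+hg_1$. The symbol of such an operator is the sum of two parts:

- a real symbol that lies in $S(\ell)$ together with its $X$-derivative;
- the symbol $\int\operatorname{sgn}(h)g_1e^{i\xi h}dh$, which lies in $S(\langle\xi\rangle^{-1})$ by integration by parts.

So the one-curve terms contribute $\varepsilon^2(i\xi m+R)$.

For smaller $\xi$, each seminorm of these symbols is bounded by a power of $2^j$. Composition with $\Delta_j$ multiplies the symbol by a real cutoff to $\langle\xi\rangle\approx2^j$. The errors are terms of one lower order at the same frequencies, and smoothing terms of size $O(2^{-nj})$ for every $n$. Summing over $j$, we find that $\rho(\mathcal A_u-\mathcal A^0)$ has symbol
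$$i\xi\rho^\delta m+\rho^{\delta-\nu}R.\tag{4.11}$$

Conjugation by powers of $\rho$ preserves the form (4.11). Passing to Weyl symbols changes only $R_0$ and $R$, because $\rho\partial_xM$ is bounded with all its symbol derivatives and $\rho\partial_\sigma m\in S(\ell)$. Since $\delta\ge\nu+\gamma$, this proves (4.9).

The last assertion follows from (4.11) and the linearization of (4.6). ∎

## 5. A multiplier

Let $L=\partial_t-\mathcal A_u$. Take $v\in C_c^\infty((-T_0,0)\times\mathbb T)$ and put $g=L^*v$. For a Hermitian symbol $\Sigma\in S(P)$ that is smooth in $t$, (C2) gives
$$\frac d{dt}\langle\operatorname{Op}(\Sigma)v,v\rangle=\langle\operatorname{Op}(\dot\Sigma)v,v\rangle-2\operatorname{Re}\langle\operatorname{Op}(\Sigma)v,g\rangle+O\big([v]^2_{\langle\xi\rangle^{-1/2}P/\rho}\big),\tag{5.1}$$
where
$$\dot\Sigma=\Sigma_t-\Sigma\mathfrak a^*-\mathfrak a\Sigma-\tfrac1{2i}\big(\{\Sigma,\mathfrak a^*\}+\{\mathfrak a,\Sigma\}\big).$$

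Let $1\le n\le n'$ and $0<\vartheta\le1$. Put
$$\omega(\varphi)=e^{n\varphi}+\vartheta e^{n'\varphi},\qquad\mu=\omega'/\omega\in[n,n'].$$
Unless stated otherwise, constants may depend on $n$ and $n'$, but not on $\vartheta$, $u$ or $v$. Define
$$\tilde\rho=(\mathsf d^2+c_1t^2)^{1/2},\qquad\varphi_1=2\log\langle\xi\rangle+N\log\frac6{\tilde\rho+\langle\xi\rangle^{-2/\nu}},\qquad P_1=\frac{\rho^{2p+2\delta}}{\omega(\varphi_1)^2}.$$

**Lemma 5.** *One can choose $c_1\in(0,1)$ and $N$, independently of $n$ and $n'$, so that the following holds. There is a Hermitian $\Sigma\in S_{\rm reg}(\rho P_1)$ with $\dot\Sigma\in S(\langle\xi\rangle^{1/5}P_1)$ and*
$$\dot\Sigma\ge P_1-C\big(\rho^\gamma\ell+\langle\xi\rangle^{-1/2}\big)P_1 .$$

*Proof.* We work over $|x|<1$ in rotated coordinates. Until Step 4 we assume that $|\xi|\ge1$ and that $\rho$ is small.

*Step 1: the characteristic set.* Let $\Gamma=\{(x,t,k,s):s\in\mathbb R,\ s^2=q\}$. By Lemma 2 this is a smooth manifold, and $\kappa\gtrsim1$ on it. On $\Gamma$, the vector $\mathbf e=(s,1)^T$ is an eigenvector of $kM^T$ with eigenvalue $k(c+As)$. Define the vector field
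$$\mathcal Ha=2s\big(a_t+\{a,k(c+As)\}\big).$$
It is smooth across $s=0$, since
$$\mathcal Ht=2s,\qquad\mathcal Hx=V,\qquad\mathcal Hk=k(2sc_x+2qA_x+Aq_x),$$
$$\mathcal Hs=q_t+\{q,kc\}+s\{q,kA\}.$$
Here $V$ is the quantity in Lemma 2, so $V\approx\log(2+\kappa)$.

Put $\mathcal Y=\rho V^{-1}\mathcal H$, so that $\mathcal Yx=\rho$. Write $V=V_0+sV_1$. Then $V^{-1}=(V_0-sV_1)/(V_0^2-qV_1^2)$. The denominator is $\gtrsim\log^2(2+\kappa)$ for $q\ge0$, and hence also for slightly negative $q$. Consequently $\mathcal Y$ preserves the class of functions $\alpha s+\beta$, with $\alpha,\beta$ bounded regular symbols on a fixed neighborhood of $\{q\ge0\}$.

To a real function $a=\alpha s+\beta$ associate the matrix
$$\Sigma_a=\begin{pmatrix}\alpha&\beta\\\beta&\alpha q\end{pmatrix}.$$
Then $\Sigma_aM^T=M\Sigma_a$ and $\Sigma_a\mathbf e=a\,(1,s)^T$. Moreover
$$\mathbf e^T\big(\partial_t\Sigma_a+\{\Sigma_a,kM^T\}\big)\mathbf e=\mathcal Ha.\tag{5.2}$$
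Indeed, with $\mathcal D=\partial_t+\{\cdot,kc\}$, both sides of (5.2) expand to
$$2q\,\mathcal D\alpha+\alpha\,\mathcal Dq+2q\{\beta,kA\}+kA\{\beta,q\}+s\big(2\mathcal D\beta+2q\{\alpha,kA\}+kA\{\alpha,q\}+\alpha\{q,kA\}\big).$$

*Step 2: positivity on $\Gamma$.* We have
$$a_0:=\mathcal Y\log\tilde\rho=\rho\tilde\rho^{-2}\,(x+2c_1ts/V).$$
Since $\mathcal Y(ts/V)=O(\rho)$, we can fix $c_1$ so small that $\mathcal Y(x+2c_1ts/V)\ge\rho/2$. Then $\mathcal Ya_0\ge\frac12-C|a_0|$.

Set $a=-N^{-1}\mathcal Y\varphi_1$. On $\Gamma$ we have $\langle\xi\rangle^{-2/\nu}\lesssim\rho^2$. Hence $a-a_0$ and $\mathcal Y(a-a_0)$ are $O(N^{-1}+\rho)$. For large $N$ and small $\rho$ it follows that
$$\mathcal Ya\ge\tfrac14-C|a|.$$

Extend the coefficients $\alpha,\beta$ of $a$ by cutting them off in $\{q<0\}$. Define the Hermitian symbol
$$Z=P_1^{-1}\Big[\partial_t(\rho P_1\Sigma_a)+\operatorname{sym}\{\rho P_1\Sigma_a,kM^T\}\Big]-\Sigma_aR_0^*-R_0\Sigma_a,$$
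where sym denotes the symmetric part. It is regular, independent of $u$, and $O(\log(2+\kappa))$.

We have $|\Sigma_a\mathbf e|\le2|a|$ and $\mathcal Y\log(\rho P_1)=2\mu Na+O(1)$. So (5.2), applied to $\rho P_1a$, gives on $\Gamma$
$$\mathbf e^TZ\mathbf e\ge V\big(\tfrac14-C|a|+2\mu Na^2\big).$$
Here $C$ is independent of $N$, $n$ and $n'$. Since $\mu\ge1$, we can fix $N$ so large that
$$\mathbf e^TZ\mathbf e\ge V/8\qquad\text{on }\Gamma.\tag{5.3}$$

*Step 3: positivity as a matrix.* We find a Hermitian $\Theta\in S_{\rm reg}(1)$, supported where $\kappa$ is bounded, such that $Z+i(\Theta M^T-M\Theta)$ is uniformly positive definite.

In front coordinates, $\Sigma_a$ and $M$ are diagonal up to terms exponentially small in $\kappa$. So the off-diagonal entries of $Z$ in these coordinates are bounded. By (5.3), its diagonal entries tend to $+\infty$ with $\kappa$. Thus $\Theta=0$ works for large $\kappa$.

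Now let $\kappa$ be bounded, and return to rotated coordinates. For real $\theta_1,\theta_2$,
$$\Theta=\begin{pmatrix}0&i\theta_2\\-i\theta_2&\theta_1\end{pmatrix}\quad\text{gives}\quad i(\Theta M^T-M\Theta)=A\begin{pmatrix}-2\theta_2&-i\theta_1\\i\theta_1&2q\theta_2\end{pmatrix}.$$
Since $|A|\gtrsim1$, for any real bounded regular symbol $\zeta$ we can turn $Z$ into
$$\begin{pmatrix}\zeta&z_1\\z_1&z_0-q\zeta\end{pmatrix},\qquad z_0=Z_{22}+qZ_{11},\quad z_1=\operatorname{Re}Z_{12}.$$
By (5.3), $z_0-2\sqrt q\,|z_1|\gtrsim1$ for $q\ge0$. By uniform continuity, $z_0\gtrsim1$ also for slightly negative $q$. We choose $\zeta$ in two overlapping regions:

- A large constant $\zeta$ makes the matrix uniformly positive for $q\le0$, and hence for $q\le2q_0$ with some $q_0>0$.
- For $q\ge q_0$ take $\zeta=z_0/(2q)$. The determinant is then $z_0^2/(4q)-z_1^2\gtrsim1$.

Positivity is a convex condition on $\Theta$, so a partition of unity in $q$ and $\kappa$ combines the three choices.

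*Step 4: the remaining terms.* Let $\chi_1(x)$ be supported in $(-1,1)$ and equal to $1$ near $0$. Put
$$\Sigma=C_0\,\rho P_1\,\chi_1(x)\,(1-\chi(\xi))\,\big(\Sigma_a+\xi^{-1}\Theta\big).$$
The first-order term $ik(\Sigma_aM^T-M\Sigma_a)$ vanishes. The other first-order term is a multiple of $P_1\xi\rho^{\nu+\gamma}[\Sigma_a,m]$. It lies in $S(\rho^\gamma\ell P_1)$, because $[\Sigma_a,m]$ decays exponentially in $\kappa\approx\rho^\nu|\xi|$.

By (4.9), therefore,
$$\dot\Sigma=C_0P_1\chi_1(1-\chi)\big(Z+i(\Theta M^T-M\Theta)\big)\quad\text{modulo }S\big((\rho^\gamma\ell+\langle\xi\rangle^{-1/2})P_1\big).$$
Step 3 gives the claim for large $C_0$ when $\rho$ is small and $|\xi|\ge1$. In the other regions the claim follows from $|\dot\Sigma|\lesssim\ell P_1$. ∎

## 6. The linear estimate

The group velocity grows like $\log|k|$, so waves of very high frequency can travel around the whole curve. We control them with a second weight:
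$$\varphi_2=(1-\tau^{\gamma/2})\log\langle\tau k\rangle+N_2\log\frac1\tau,\qquad P_2=\frac1{\tau\,\omega(\varphi_2)^2},\qquad P=P_1+P_2 .$$
We require $N_2\ge N+10$ and $T_0^{\gamma/2}\le\frac12$. Put $\Xi=\langle\xi\rangle\langle\rho^\nu\xi\rangle^{-4}$. We use three elementary comparisons.

**(W1)** If $\langle\xi\rangle\lesssim1/\tau$, then $\varphi_2-\varphi_1\ge8\log(1/\tau)-C$. Hence $P_2\lesssim\tau^4P_1$.

**(W2)** If $\langle\xi\rangle\ge\tau^{-2N_2}$, then $\varphi_1-\varphi_2\ge\frac12\log\langle\xi\rangle$. Hence $P_1\lesssim\langle\xi\rangle^{-1}P_2$.

**(W3)** Either $\rho^\nu\ge\langle\xi\rangle^{-1/2}$, and then $\Xi\lesssim\langle\xi\rangle^{-1}$, or else $\tau\le\rho\le\langle\xi\rangle^{-5}$.

**Proposition 6.** *One can choose $N_2$ and $T_0$, independently of $n$ and $n'$, so that for all admissible $u$ and all $v\in C_c^\infty((-T_0,0)\times\mathbb T)$,*
$$\|v\|_P\le C_{n,n'}\,\|L^*v\|_{\langle\xi\rangle\rho^2P}.$$

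*Proof.* Write $\mathcal G=\|g\|_{\langle\xi\rangle\rho^2P}$. In Steps 1–3 we integrate (5.1) in time. There are no boundary terms, and the term containing $g$ is handled by (C1) and Young's inequality.

*Step 1: the main multiplier.* Lemma 5 and (C3) give
$$\|v\|_{P_1}\lesssim\|v\|_{\rho^\gamma\ell P_1}+\|v\|_{\langle\xi\rangle^{-1/2}P_1}+\mathcal G.\tag{6.1}$$

*Step 2: very high frequencies.* Take the scalar symbol $\Sigma=\tau P_2=\omega(\varphi_2)^{-2}$. It is independent of $\sigma$, and $|\Sigma_k|\le C\mu\Sigma\rho/\langle\xi\rangle$.

The part of $\dot\Sigma$ coming from $ik(M^T-M)$ lies in $S(\Xi P_2)$, by (2.7). By (4.9), the rest is at most
$$\mu\Sigma\Big(-2\partial_t\varphi_2+\frac C\rho(1+\rho^\gamma\ell)\Big),$$
with $C$ independent of $n$, $n'$, $N_2$ and $T_0$. Now
$$\tau\,\partial_t\varphi_2\ge\tfrac\gamma2\tau^{\gamma/2}\log\langle\tau k\rangle+N_2-1,\qquad\frac\tau\rho(1+\rho^\gamma\ell)\le C\big(1+\tau^\gamma\log\langle\tau k\rangle\big).$$
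We fix $N_2$ large and $T_0$ small so that this rest is at most $-P_2$. By (C3),
$$\frac d{dt}\langle\operatorname{Op}(\tau P_2)v,v\rangle+C^{-1}[v]_{P_2}^2\le C[v]^2_{(\Xi+\langle\xi\rangle^{-1/2})P_2}+C[g]^2_{\tau^2P_2}.\tag{6.2}$$
By (W1) and (W3), $\Xi P_2\lesssim\langle\xi\rangle^{-1}P$. Therefore
$$\|v\|_{P_2}\lesssim\|v\|_{\langle\xi\rangle^{-1/2}P}+\mathcal G.\tag{6.3}$$

*Step 3: the logarithmic error in (6.1).* Put
$$\varpi=\frac{\rho\langle\xi\rangle}{1+\rho\langle\xi\rangle},\qquad\Pi=\varpi\rho^\gamma\ell P_1 .$$
For the scalar symbol $\Sigma=\tau\Pi$, (4.9) gives
$$\dot\Sigma=-\Pi\quad\text{modulo }S\big(\tfrac\tau\rho(\ell+\Xi)\Pi\big).$$
We have $\tau\rho^{\gamma-1}\le\tau^\gamma$, and $\varpi\Xi\lesssim\langle\xi\rangle^{-1}$ by (W3). Hence
$$\|v\|_\Pi\lesssim\|v\|_{(\tau^\gamma\ell^2+\langle\xi\rangle^{-1/4})P_1}+\mathcal G .$$

Also $(1-\varpi)\rho^\gamma\le\langle\xi\rangle^{-\gamma}$. By (W2), $\tau^\gamma\ell^2P_1\lesssim\langle\xi\rangle^{-\gamma'}P$ with $\gamma'=\gamma/(4N_2)$. Combining these bounds with (6.1) and (6.3), we get
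$$\|v\|_P\lesssim\|v\|_{\langle\xi\rangle^{-\gamma'}P}+\mathcal G.$$

Let $Q=\rho^{2p+2\delta}\langle\xi\rangle^{-2K}$, with $K$ so large that $\langle\xi\rangle^4Q\lesssim P_1$ and $K\ge n'+2$. For every $\varsigma>0$ we have $\langle\xi\rangle^{-\gamma'}P\le\varsigma P+C_\varsigma Q$. So
$$\|v\|_P\lesssim\|v\|_Q+\mathcal G.\tag{6.4}$$

*Step 4: low frequencies.* By (6.4), it suffices to prove that for every $\varsigma>0$,
$$\|v\|_Q\le C\varsigma\|v\|_{\langle\xi\rangle^4Q}+C_\varsigma\mathcal G.\tag{6.5}$$
We treat three regions. An indicator function in a weight means that the integrals defining the norm are restricted to that set.

*(i) Small $\rho$.* Let $\mathcal O_\lambda=\{\lambda\le\rho\le2\lambda\}$ and $\mathcal O'_\lambda=\{\lambda/C_1\le\rho\le C_1\lambda\}$. The constant $C_1$ is large compared with the supports of all the kernels. We claim that there is $\lambda_0>0$ such that, for $\lambda\le\lambda_0$,
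$$\|v\|_{1_{\mathcal O_\lambda}Q}\le\varsigma\|v\|_{1_{\mathcal O'_\lambda}\langle\xi\rangle^4Q}+\lambda_0^{-1}\|g\|_{1_{\mathcal O'_\lambda}\rho^2Q}.\tag{6.6}$$

Otherwise there are counterexamples $(u_i,v_i)$ at scales $\lambda_i\to0$. Rescale $(x,t)$ by $\lambda_i$, normalize the left side to $1$, and extend $v_i$ by zero to $t\ge0$. On a fixed large annulus, $v_i$ is then locally bounded in $L^2_tH_x^{2-K}$, and $g_i\to0$ locally in $L^2_tH_x^{-K}$.

By the equation, $\partial_tv_i$ is locally bounded in $L^2_tH_x^{-K}$. By the Aubin–Lions lemma, a subsequence converges locally in $L_t^2H_x^{-K}$ to some $v_\infty\ne0$, which vanishes for $t>0$.

By Lemma 4, $(\partial_t-\mathcal A_\infty)^*v_\infty=0$ on the intersection of the annulus with the conic neighborhood of Lemma 1. This system is elliptic with analytic coefficients, so $v_\infty$ is analytic on that connected set. It vanishes on an open subset, so $v_\infty=0$. This contradiction proves (6.6).

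Summing the squares of (6.6) over dyadic $\lambda\le\lambda_0$ gives (6.5) on $\{\rho\le\lambda_0\}$.

*(ii) The region $\rho\ge\lambda_0$, $\tau\le\tau_1$.* Let $\tau_1\le\lambda_0/2$, so that $\mathsf d\ge\lambda_0/2$ here. Apply Poincaré's inequality in $t$ to $\Delta_jv$, which vanishes near $t=0$, and use $v_t=-\mathcal A_u^*v-g$. The contribution of this region is at most
$$C(\lambda_0)\,\tau_1\big(\|v\|_{\langle\xi\rangle^4Q}+\mathcal G\big).$$
We fix $\tau_1$ so that $C(\lambda_0)\tau_1\le\varsigma$.

*(iii) The region $\tau\ge\tau_1$.* Here $\Xi$ is bounded. For large $C_2$, the energy
$$\mathcal E=\langle\operatorname{Op}(\tau P_2)v,v\rangle+C_2\|v\|_{H^{-K}(\mathbb T)}^2$$
is comparable to $[v]_{P_2}^2$. By (6.2) and the equation, $\mathcal E'\le C(\tau_1)(\mathcal E+[g]^2_{P_2})$. Since $\mathcal E(-T_0)=0$, Gronwall's inequality bounds the contribution of this region by $C(\tau_1)\mathcal G$.

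This proves (6.5) and the proposition. ∎

## 7. The nonlinear problem

### 7.1. Spaces

Let $\Lambda=\exp\min(\varphi_1,\varphi_2)\ge1$, and let $\Lambda_j$ be its value at $\xi=2^j$. Then
$$\Lambda_0\approx1,\qquad2^{i/2}\lesssim\Lambda_{j+i}/\Lambda_j\lesssim2^{Ci},\qquad|\rho\partial_t\log\Lambda_j|\lesssim2^j.\tag{7.1}$$
For the lower bound, use (W1) when $\langle\xi\rangle\lesssim1/\tau$, and $1-\tau^{\gamma/2}\ge\frac12$ otherwise. For the last bound, note that $\varphi_2\le\varphi_1$ forces $1/\tau\lesssim\langle\xi\rangle^{1/2}$.

Define
$$\|f\|_{(n)}=\|f\|_{\Lambda^{2n}\rho^{-2}},\qquad\|u\|_{(n)}^+=\|u\|_{(n)}+\|\rho\partial_tu\|_{(n)}.$$
We record three consequences of (7.1).

First, apply the one-dimensional Sobolev inequality in $\sigma$ and in $t$, on boxes of side comparable to $2^{-j}\rho$. This gives
$$|(\rho\partial_\sigma)^i\Delta_ju|\lesssim2^{ij}\Lambda_j^{2-n}\|u\|^+_{(n)}.\tag{7.2}$$

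Second, suppose that $f=\sum f_j$ with $|(\rho\partial_\sigma)^if_j|\lesssim\rho^\gamma2^{ij}\Lambda_j^{-n-1}$ for all $i$. Then $|\Delta_jf|\lesssim\rho^\gamma\Lambda_j^{-n-1}$. Since $\iint_{\tau<T}\rho^{2\gamma-2}\,d\sigma\,dt\lesssim T^{2\gamma}$, we get
$$\|1_{\tau<T}f\|_{(n)}\lesssim T^\gamma.\tag{7.3}$$

Third,
$$\|(1-S_j)v\|^+_{(n)}\lesssim2^{-j/2}\|v\|^+_{(n+1)},\qquad\|S_jv\|^+_{(n)}\le C_{j,n}\|v\|^+_{(0)}.\tag{7.4}$$

For $0<T\le T_0$, put
$$\mathcal L_u=\rho\partial_t+(p+\delta)\rho_t-\mathcal T_u=\rho^{1-p-\delta}L\rho^{p+\delta},\qquad f(u)=1_{\tau<T}\big(N_u(u)-\mathcal T_uu\big).$$
A solution of $\mathcal L_uu=f(u)$ on $(-T_0,0)$ solves (4.3) on $(-T,0)$. Since $\mathcal T_u$ has order less than $2$ and $\langle\xi\rangle\lesssim\Lambda^2$,
$$\|\mathcal T_uv\|_{(n)}\lesssim\|v\|_{(n+4)},\qquad\|\mathcal L_uv\|_{(n)}\lesssim\|v\|^+_{(n+4)}.\tag{7.5}$$

### 7.2. The loss and the gain

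**Lemma 7.** *Let $u$ be admissible, let $0\le n\le n'$, and let $f$ be real with $\|f\|_{(n'+10)}<\infty$. Then $\mathcal L_uv=f$ has a real solution on $(-T_0,0)$ such that*
$$\|v\|^+_{(n)}\le C\|f\|_{(n+10)},\qquad\|v\|^+_{(n')}\le C\|f\|_{(n'+10)},\qquad C=C(n,n').$$

*Proof.* We may assume $f\ne0$. Use Proposition 6 with the exponents $n+10$ and $n'+10$, and with $\vartheta=\|f\|_{(n+10)}/\|f\|_{(n'+10)}$. By the Hahn–Banach theorem, $Lw=\rho^{p+\delta-1}f$ has a solution with
$$\|w\|_{1/(\langle\xi\rangle\rho^2P)}\lesssim\|\rho^{p+\delta-1}f\|_{1/P}.$$
We may take $w$ real.

Using (W1) when $\langle\xi\rangle\le1/\tau$, and $\rho\ge\tau\ge\langle\xi\rangle^{-1}$ otherwise, we have
$$\rho^{2p+2\delta}\,\omega(\log\Lambda)^{-2}\lesssim P\lesssim\langle\xi\rangle^4\rho^{2p+2\delta}\,\omega(\log\Lambda)^{-2}.$$
Since $\langle\xi\rangle^5\lesssim\Lambda^{10}$, the function $v=\rho^{-p-\delta}w$ satisfies
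$$\|v\|_{(n+5)}+\vartheta\|v\|_{(n'+5)}\lesssim\|f\|_{(n+10)}+\vartheta\|f\|_{(n'+10)}.$$
The two terms on the right are equal, which gives both bounds for $v$. The equation and (7.5) then give the bounds for $\rho\partial_tv$. ∎

**Lemma 8.** *There is $n_0\ge20$ such that, for $n\ge n_0$ and admissible $u$,*
$$\|f(u)\|_{(n+40)}\le C_nT^\gamma\big(1+\|u\|^+_{(n)}\big)^2.$$

*Proof.* Telescoping $N_u(S_ju)$ gives $N_u(u)-\mathcal T_uu=N_u(0)+\sum_jf_j$, where
$$f_j=\int_0^1\Big[N_u'(S_{j-1}u+\lambda\Delta_ju)-N_u'(S_{\lfloor j/10\rfloor}u)\Big]\Delta_ju\,d\lambda .$$
By (7.1) and (7.2), the two arguments of $N_u'$ differ by $O(2^{ij}2^{-(n-2)j/20}\|u\|^+_{(n)})$ in the norm $|\cdot|_i$. Lemma 3(b) therefore gives
$$|(\rho\partial_\sigma)^if_j|\lesssim\rho^\gamma\,2^{(i+4)j}\,2^{-(n-2)j/20}\,\Lambda_j^{2-n}\,\big(\|u\|^+_{(n)}\big)^2.$$
Since $\Lambda_j\lesssim2^{Cj}$, we have $2^{4j-(n-2)j/20}\lesssim\Lambda_j^{-43}$ for all large $n$. Now apply (7.3), using Lemma 3(a) for the term $N_u(0)$. ∎

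### 7.3. The fixed point

By (7.2), there is $b_{n_0}>0$ such that $\|u\|^+_{(n_0)}\le b_{n_0}$ implies that $u$ is admissible.

We construct $T$, further constants $b_n$ for $n>n_0$, and constants $D_m$, so that the following holds for every $m\ge n_0$.

**(H$_m$)** If $\|u\|^+_{(n)}\le b_n$ for $n_0\le n\le m$, then $\mathcal L_uv=f(u)$ has a solution $v_m$ with
$$\|v_m\|^+_{(n)}\le(1-2^{n_0-m-1})\,b_n\quad(n_0\le n\le m),\qquad\|v_m\|^+_{(m+21)}\le D_m .$$

For $m=n_0$, Lemmas 7 and 8 give a solution with $\|v\|^+_{(n_0+21)}\le CT^\gamma$. We fix $T$ so that $CT^\gamma\le b_{n_0}/2$.

Assume (H$_m$), and put
$$g_j=f(u)-\mathcal L_uS_jv_m=\mathcal L_u(1-S_j)v_m .$$
By (7.4), (7.5) and Lemma 8,
$$\|g_j\|_{(m+10)}\le C_m2^{-j/2}D_m,\qquad\|g_j\|_{(m+32)}\le C(m,j,b_m,D_m).$$
Solve $\mathcal L_u\tilde v=g_j$ by Lemma 7 with $(n,n')=(m,m+22)$, and set $v_{m+1}=S_jv_m+\tilde v$. Then $\mathcal L_uv_{m+1}=f(u)$ and
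$$\|v_{m+1}-v_m\|^+_{(m)}\le C_m2^{-j/2}D_m.$$
Choose $j$, independently of $u$, so that the right side is at most $2^{n_0-m-2}\min_{n_0\le n\le m}b_n$. Then $\|v_{m+1}\|^+_{(m+22)}\le D_{m+1}$, for a constant $D_{m+1}$ that depends only on quantities already chosen. Setting $b_{m+1}=2D_{m+1}$ proves (H$_{m+1}$).

Let $\mathcal K$ be the set of real functions $u$ with $\|u\|^+_{(n)}\le b_n$ for all $n\ge n_0$. Give it the topology of locally uniform convergence on $(-T_0,0)\times\mathbb T$. It is convex, and it is compact by the Arzelà–Ascoli theorem and Fatou's lemma. By (7.2), convergence in $\mathcal K$ implies locally uniform convergence of all $\sigma$-derivatives.

For $u\in\mathcal K$ let
$$\Psi(u)=\{v\in\mathcal K:\ \mathcal L_uv=f(u)\}.$$
This set is convex. It is nonempty, because the sequence $v_m$ converges in every norm to one of its elements.

The graph of $\Psi$ is closed. Indeed, on compact time intervals $N_u(u)$ and $\mathcal T_uv$ depend continuously on $u$ and $v$ in the $C^\infty(\mathbb T)$ topology, and $\partial_tv$ passes to the limit in distributions.

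The Kakutani–Fan–Glicksberg theorem [Gl] states that a map from a nonempty compact convex subset of a Hausdorff locally convex space to its nonempty convex subsets has a fixed point if its graph is closed. Hence there is $u\in\mathcal K$ with $\mathcal L_uu=f(u)$.

### 7.4. Proof of the theorem

The curve $z=z^0+\rho^{p+\delta}u\,\mathbf n$ solves (4.1) for $-T<t<0$. It is simple and lies in $\{y>0\}$, because $u$ is admissible. By (7.2), $|u(t)|_i$ is bounded uniformly in $t$ for every $i$. So $z$ is smooth in $\sigma$, and then also in $t$ by the equation. These bounds give (1.2) and the uniform regularity and separation outside the strip.

Translate the curve by $x_*(t)=\int_0^tU$, which is Lipschitz by (4.2). Together with its mirror image, the translated curve solves (1.1). We decrease $T$ to include the initial time.

Since $y_2\approx y_1-y_2\approx(x^2+t^2)^{p/2}$, both the distance between the patches and the width of each neck are comparable to $|t|^p$.

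By (1.2), the curvature is $O(\rho^{p-2})$. The function $Y_1(\cdot,-1)$ grows like $|x|^p$, so $\partial_x^2Y_1(x_1,-1)\ne0$ for some $x_1$. By (1.2) and homogeneity, the curvature is comparable to $|t|^{p-2}$ on an arc of length comparable to $|t|$ around $x=x_1|t|$. Thus the maximal curvature is comparable to $|t|^{p-2}$, and the squared $L^2$ norm of the curvature is $\gtrsim|t|^{2p-3}\to\infty$. ∎
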